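\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\G{{\mathbf G}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\frm{\mathfrak{m}}
\def\frn{\mathfrak{n}}
\def\frq{\mathfrak{q}}
\def\Dsg{D_{\rm sg}}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\repdim}{rep.dim}
\DeclareMathOperator{\stmod}{\underline{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

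\title[The representation dimension of truncated polynomial algebras]{Singularity categories of complete intersections and the representation dimension of truncated polynomial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $\sum_i 1/a_i\leq 1/2$, then the algebra $k[x_1,\ldots,x_r]/(x_1^{a_1},\ldots,x_r^{a_r})$ has representation dimension $2r$ and its stable category has Rouquier dimension $2r-2$. The same holds for quantum complete intersections at roots of unity. We also show that if $G$ is a finite group of $p$-rank $r$, then the Loewy length of its group algebra in characteristic $p$ is at least $\lfloor 2r(1-1/p)\rfloor+1$; for $p\geq 2r$, this is optimal up to $1$. Furthermore, we bound from below the dimension of the singularity category of a local complete intersection in terms of the order of its equations and, when the log canonical threshold is at most $1$, in terms of that threshold. For both the representation dimension and the Loewy length, the known lower bound was $r+1$.
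\end{abstract}

\maketitle

\section{Introduction}

The representation dimension was introduced by Auslander \cite{Aus} in order to measure how far an algebra is from having finite representation type. Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field $k$. One defines $\repdim(\Lambda)$ as the smallest global dimension of an algebra $\End_{\Lambda}(M)$, where $M$ is a finitely generated $\Lambda$-module that is both a generator and a cogenerator. This number is at most $2$ precisely when $\Lambda$ has finite representation type. It is hard to compute, and no example with $\repdim(\Lambda)>3$ was known until Rouquier \cite{Rou1} treated the exterior algebras.

Rouquier's method relies on his notion of dimension for triangulated categories \cite{Rou2}. If $\Lambda$ is self-injective and not semisimple, then
\begin{equation}\label{eq_Rouquier}
\dim\stmod(\Lambda)+2\leq\repdim(\Lambda)\leq\ell\ell(\Lambda),
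\end{equation}
where $\stmod(\Lambda)$ is the stable module category and $\ell\ell(\Lambda)$ is the Loewy length.

In this note we consider the truncated polynomial algebras
\begin{equation}\label{eq_Lambda}
\Lambda=k[x_1,\ldots,x_r]/(x_1^{a_1},\ldots,x_r^{a_r}),\quad\text{with}\quad r\geq 1\quad\text{and}\quad a_1,\ldots,a_r\geq 2.
\end{equation}
In characteristic $p$, these include the group algebras of all nontrivial abelian $p$-groups. It is known that
\begin{equation}\label{eq_known}
r+1\leq\repdim(\Lambda)\leq 2r.
\end{equation}
The lower bound is due to Oppermann \cite{Opp1} for elementary abelian groups and it holds for every Artinian complete intersection of codimension $r$ by \cite{BIKO}. The upper bound follows from a result of Xi \cite{Xi} on tensor products; see also \cite{BO}. This leaves open the problem of locating $\repdim(\Lambda)$ in the interval (\ref{eq_known}). In the cases with $r\geq 2$ in which we know that it has been computed, the answer is $r+1$. This happens when all $a_i$ are equal to $2$, by (\ref{eq_Rouquier}), and when $r=a_1=2$, by a theorem of Holm and Hu \cite{HH}.

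Our main result says that once the exponents are large compared to $r$, the answer lies at the other end of the interval.

\begin{thm}\label{thm_main}
If $\Lambda$ is as in (\ref{eq_Lambda}) and $\frac{1}{a_1}+\ldots+\frac{1}{a_r}\leq\frac{1}{2}$, then
$$\repdim(\Lambda)=2r\quad\text{and}\quad\dim\stmod(\Lambda)=2r-2.$$
\end{thm}

There is no restriction on the characteristic of $k$. For example, $k[x,y]/(x^4,y^4)$ has representation dimension $4$. We obtain the theorem as the extremal case of a bound that applies to arbitrary exponents.

\begin{thm}\label{thm_blocks}
Let $\Lambda$ be as in (\ref{eq_Lambda}). If $\{1,\ldots,r\}=I_1\sqcup\ldots\sqcup I_b$ is a partition such that each $\sigma_l=\sum_{i\in I_l}\frac{1}{a_i}$ is at most $1$, then
$$\dim\stmod(\Lambda)\geq 2r-1-\sum_{l=1}^b\lceil 2\sigma_l\rceil.$$
In particular, if $a_1=\ldots=a_r=a$, then $\dim\stmod(\Lambda)\geq\lfloor 2r(1-\frac{1}{a})\rfloor-1$.
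\end{thm}

For the proof, we use a theorem of Orlov \cite{Orl} to replace a complete intersection defined by $f_1,\ldots,f_r$ by the hypersurface defined by $\sum_iu_if_i$. On this hypersurface we follow the strategy of Oppermann \cite{Opp2}, which bounds the dimension using the self-extensions of a general member of a family of modules. What is new is the choice of the family, together with the proof that the product of these self-extensions is nonzero. Our modules are fat points on a birational model of the ambient space. After multiplying by a few more extension classes, the product is detected by a Grothendieck residue, which we express via Hochschild homology as in Lipman's work \cite{Lip}.

Bergh and Oppermann \cite{BO} proved the upper bound in (\ref{eq_known}) for all \emph{quantum complete intersections}
$$\Lambda_q=k\langle x_1,\ldots,x_r\rangle/\big(x_i^{a_i}\ \text{for all}\ i,\ \ x_ix_j-q_{ij}x_jx_i\ \text{for}\ i<j\big),\quad\text{with}\quad q_{ij}\in k^*,$$
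and the lower bound for the homogeneous ones. Our results carry over to this setting at roots of unity.

\begin{cor}\label{cor_quantum}
If all $q_{ij}$ are roots of unity, then Theorems~\ref{thm_main} and \ref{thm_blocks} hold with $\Lambda_q$ in place of $\Lambda$.
\end{cor}

We next turn to finite groups. Benson conjectured that in characteristic $p$, the Loewy length of the group algebra of a finite group is larger than the $p$-rank of the group. This was proved, using (\ref{eq_Rouquier}), by Rouquier \cite{Rou1} for $p=2$ and by Oppermann \cite{Opp1} for all $p$. The next corollary recovers their bound for $p=2$ and nearly doubles it for large $p$.

\begin{cor}\label{cor_groups}
If ${\rm char}(k)=p>0$ and $G$ is a finite group of $p$-rank $r\geq 1$, then
$$\ell\ell(kG)\geq\repdim(kG)\geq\dim\stmod(kG)+2\geq\big\lfloor 2r\big(1-\tfrac{1}{p}\big)\big\rfloor+1.$$
If $p\geq 2r$ and the Sylow $p$-subgroups of $G$ are abelian, then $\dim\stmod(kG)=2r-2$.
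\end{cor}

For $p\geq 2r$, the corollary gives $\ell\ell(kG)\geq 2r$. This can be improved by at most $1$: for odd $p$, the group $SL_2({\mathbf F}_{p^r})$ has $p$-rank $r$ and its group algebra has Loewy length $2r+1$ by \cite{AJL}.

The same method applies to the singularity category $\Dsg(Z)$ of a local complete intersection $Z$ of any dimension. If $Z$ has embedding codimension $r$ at some point, then $\dim\Dsg(Z)\geq r-1$ by \cite{BIKO}. This is the case $a=2$ of the following statement.

\begin{thm}\label{thm_order}
Let $X$ be a smooth, irreducible variety of dimension $n$ over $k$ and let $Z\subseteq X$ be a closed subscheme that is locally a complete intersection, of pure codimension $r$. If the ideal of $Z$ is contained in $\frm_P^a$ for some point $P\in X$ and some $a\geq 2$, then
$$\dim\Dsg(Z)\geq r-2+\min\{n,\lfloor a/2\rfloor\}.$$
\end{thm}

In particular, every Artinian complete intersection in $r$ variables whose equations have order at least $2r$ has representation dimension at least $2r$.

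Over $\C$, the sum $\sum_i1/a_i$ that appears in Theorem~\ref{thm_main} is the log canonical threshold of the ideal $(x_1^{a_1},\ldots,x_r^{a_r})$. Our last result shows that this invariant gives a lower bound for arbitrary equations as well.

\begin{thm}\label{thm_lct}
Let $X$ be a smooth, irreducible complex variety of dimension $n$ and let $Z\subseteq X$ be a closed subscheme that is locally a complete intersection, of pure codimension $r\geq 2$. If $\lct(X,Z)\leq 1$, then
$$\dim\Dsg(Z)\geq\lfloor n+r-1-2\lct(X,Z)\rfloor.$$
\end{thm}

We stress that we prove no new upper bounds. In particular, when $\sum_i1/a_i>1/2$ we do not determine the dimension of $\stmod(\Lambda)$. It is natural to ask whether it is always equal to $\lfloor 2r-1-2\sum_i1/a_i\rfloor$.

\medskip

\noindent {\bf Outline of the paper}. Section~\ref{section_background} collects the facts that we use about dimensions, singularity categories, and Hochschild homology. In Section~\ref{section_criterion} we prove a general lower bound for hypersurfaces. We deduce from it Theorems~\ref{thm_main} and \ref{thm_blocks} and the two corollaries in Section~\ref{section_truncated}, and Theorems~\ref{thm_order} and \ref{thm_lct} in Section~\ref{section_lci}.

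\section{Background}\label{section_background}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic. If $Y$ is a smooth $k$-scheme of pure dimension $N$, then \emph{coordinates} on $Y$ are regular functions $y_1,\ldots,y_N$ whose differentials trivialize $\Omega_Y$; equivalently, they define an \'{e}tale morphism $Y\to\A^N$. We write $dy=dy_1\wedge\ldots\wedge dy_N$.

\subsection{The dimension of a triangulated category}
We refer to \cite{Rou2} for the material in this subsection. Let $\cT$ be a triangulated category and $G$ an object of $\cT$. We denote by $\langle G\rangle_1$ the full subcategory consisting of the direct summands of finite direct sums of shifts of $G$. For $m\geq 1$, we let $\langle G\rangle_{m+1}$ consist of the direct summands of those objects $M$ that fit in an exact triangle $M'\to M\to M''\to M'[1]$, with $M'\in\langle G\rangle_m$ and $M''\in\langle G\rangle_1$. The \emph{dimension} $\dim\cT$ is the smallest $d\geq 0$ such that $\cT=\langle G\rangle_{d+1}$ for some $G$, and it is $\infty$ if there is no such $d$.

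An exact functor $F$ maps $\langle G\rangle_m$ to $\langle F(G)\rangle_m$. This gives

\begin{lem}\label{lem_dense}
If $F\colon\cT\to\cT'$ is an exact functor such that every object of $\cT'$ is a direct summand of some $F(M)$, then $\dim\cT'\leq\dim\cT$.
\end{lem}

A morphism $\theta$ in $\cT$ is a \emph{$G$-ghost} if $\Hom_{\cT}(G,\theta[i])=0$ for all $i\in\Z$. We will use the standard Ghost Lemma in the following form.

\begin{lem}\label{lem_ghost}
Let $m\geq 1$. If for every $G\in\cT$ there is a nonzero morphism that is a composition of $m$ $G$-ghosts, then $\dim\cT\geq m$.
\end{lem}

\begin{proof}
By induction on $m$, using the long exact sequences associated to the triangles above, one sees that a composition $\theta\colon M\to M'$ of $m$ $G$-ghosts satisfies $\Hom_{\cT}(L,\theta)=0$ for all $L\in\langle G\rangle_m$. If $\theta\neq 0$, it follows that $M\notin\langle G\rangle_m$.
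\end{proof}

\subsection{Singularity categories}\label{section_Dsg}
If $Z$ is a separated scheme of finite type over $k$, then $\Dsg(Z)$ is the Verdier quotient of the bounded derived category of coherent sheaves on $Z$ by the subcategory of perfect complexes. When $Z=\Spec(R)$, we write $\Dsg(R)$. For $\Lambda$ as in (\ref{eq_Lambda}), we have an exact equivalence $\stmod(\Lambda)\simeq\Dsg(\Lambda)$ by \cite{Buc} or \cite{Ric}. Restriction to an open subset $U\subseteq Z$ is essentially surjective, hence $\dim\Dsg(Z)\geq\dim\Dsg(U)$ by Lemma~\ref{lem_dense}.

Suppose that $X$ is a smooth affine variety and $Z\subseteq X$ is defined by a regular sequence $f_1,\ldots,f_r$. By \cite[Theorem~2.1]{Orl}, the category $\Dsg(Z)$ is equivalent to the singularity category of the hypersurface in $X\times\PP^{r-1}$ defined by $\sum_iu_if_i$, where $u_1,\ldots,u_r$ are the homogeneous coordinates on $\PP^{r-1}$. Restricting to the chart $u_1\neq 0$, we obtain

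\begin{lem}\label{lem_Orlov}
With the above notation, if $H\subseteq X\times\A^{r-1}$ is the hypersurface defined by $f_1+u_2f_2+\ldots+u_rf_r$, then $\dim\Dsg(Z)\geq\dim\Dsg(H)$.
\end{lem}

Suppose next that $R$ is the coordinate ring of a hypersurface defined by a nonzero function on a smooth, irreducible, affine variety of dimension $N$. The ring $R$ is Gorenstein, of dimension $N-1$. By \cite{Buc}, every object of $\Dsg(R)$ is isomorphic to a maximal Cohen--Macaulay module, and the morphisms in $\Dsg(R)$ are computed by Tate cohomology. By \cite{Eis}, a maximal Cohen--Macaulay module has a $2$-periodic complete resolution, given by a matrix factorization. We need the following two consequences.

\begin{enumerate}
\item[(T1)] For every $G\in\Dsg(R)$, there is a $2$-periodic complex $T$ of finitely generated projective $R$-modules, with isomorphisms
$$\Hom_{\Dsg(R)}(G,M[i])\simeq H^i\big(\Hom_R(T,M)\big)\quad\text{for all}\quad i\in\Z,$$
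which are functorial in the finitely generated $R$-module $M$.
\item[(T2)] For finitely generated $R$-modules $M$ and $M'$, the canonical map
$$\Ext^i_R(M,M')\to\Hom_{\Dsg(R)}(M,M'[i])$$
is bijective for $i>\dim(R)$. In particular, it is bijective for $i=N$.
\end{enumerate}

\subsection{Pairing extensions with differential forms}\label{section_HH}
Let $S$ be a commutative $k$-algebra and $M$ an $S$-module with $\dim_kM<\infty$. The bar resolution of $M$ identifies $\Ext^N_S(M,M)$ with the Hochschild cohomology $H^N\big(S,\End_k(M)\big)$. Under this identification, the Yoneda product corresponds, up to sign, to the cup product. The class of an extension $0\to M\to M'\to M\to 0$ is represented, up to sign, by the derivation
$$S\to\End_k(M),\quad b\mapsto b\sigma-\sigma b,$$
where $\sigma\colon M\to M'$ is a $k$-linear section.

Given a Hochschild $N$-cochain $\varphi$ with values in $\End_k(M)$ and a Hochschild $N$-chain of $S$, we put
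$$\langle\varphi,b_0\otimes b_1\otimes\ldots\otimes b_N\rangle=\tr\big(b_0\varphi(b_1,\ldots,b_N)\big).$$
Since the trace vanishes on commutators, the Hochschild coboundary and boundary maps are adjoint for this pairing. We thus get a pairing between $\Ext^N_S(M,M)$ and $HH_N(S)$. On the other hand, in every characteristic there is a well-defined, functorial antisymmetrization map $\Omega^N_{S/k}\to HH_N(S)$, see \cite[Proposition~1.3.12]{Lod}. Combining the two, we obtain a bilinear map $\Ext_S^N(M,M)\times\Omega^N_{S/k}\to k$, given by
\begin{equation}\label{eq_pairing}
\langle\varphi,b_0\,db_1\wedge\ldots\wedge db_N\rangle=\sum_{\tau\in S_N}\sgn(\tau)\tr\big(b_0\varphi(b_{\tau(1)},\ldots,b_{\tau(N)})\big).
\end{equation}
If $\rho\colon S'\to S$ is a homomorphism of commutative $k$-algebras and $\varphi\vert_{S'}\in\Ext^N_{S'}(M,M)$ is obtained from $\varphi$ by restriction of scalars, then it is clear from (\ref{eq_pairing}) that
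\begin{equation}\label{eq_functorial}
\langle\varphi\vert_{S'},\omega\rangle=\langle\varphi,\rho(\omega)\rangle\quad\text{for all}\quad\omega\in\Omega^N_{S'/k}.
\end{equation}

\section{A lower bound for hypersurfaces}\label{section_criterion}

All the lower bounds stated in the Introduction will be derived from the following criterion.

\begin{thm}\label{thm_criterion}
Let $\pi\colon Y\to V$ be a morphism of smooth affine $k$-schemes of pure dimension $N$, with $V$ irreducible. Let $x_1,\ldots,x_N$ be coordinates on $V$ and $y_1,\ldots,y_N$ coordinates on $Y$, and let $H\subseteq V$ be the hypersurface defined by a nonzero function $W$. Suppose that for some $j\leq N$ and some positive integers $e_1,\ldots,e_j$, the following conditions hold:
\begin{enumerate}
\item[(a)] The subscheme $E\subseteq Y$ defined by $y_1,\ldots,y_j$ is nonempty.
\item[(b)] We have $\pi^*(W)\in(y_1^{e_1},\ldots,y_j^{e_j})^2$.
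\item[(c)] We have $\pi^*(dx)=v\,y_1^{e_1-1}\cdots y_j^{e_j-1}dy$, with $v$ invertible.
\end{enumerate}
Then $\dim\Dsg(H)\geq N-j$.
\end{thm}

\begin{rmk}
Ideals whose square contains the equation of a hypersurface were used by Buchweitz, Greuel, and Schreyer \cite{BGS} to construct infinitely many indecomposable maximal Cohen--Macaulay modules. Condition (b) is of this type. Condition (c) ensures that all the parameters in the resulting family of modules contribute to the dimension.
\end{rmk}

We begin with the residue computation. Given positive integers $e_1,\ldots,e_N$, let $\frn$ be the ideal $(y_1^{e_1},\ldots,y_N^{e_N})$ in $k[y]=k[y_1,\ldots,y_N]$. We put
$$B=k[y]/\frn^2,\quad M=k[y]/\frn,\quad\text{and}\quad M_i=k[y]/\big(y_i^{2e_i},\ y_l^{e_l}\ \text{for}\ l\neq i\big).$$
For $1\leq i\leq N$, we have an exact sequence of $B$-modules
\begin{equation}\label{eq_extension}
0\longrightarrow M\xrightarrow{\ y_i^{e_i}\ }M_i\longrightarrow M\longrightarrow 0,
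\end{equation}
whose class we denote by $\theta_i\in\Ext^1_B(M,M)$.

\begin{lem}\label{lem_residue}
For every $h\in k[y]$, the number $\langle\theta_1\cdots\theta_N,h\,dy\rangle$ is equal, up to sign, to the coefficient of $y_1^{e_1-1}\cdots y_N^{e_N-1}$ in $h$.
\end{lem}

\begin{proof}
The monomials $y^{\alpha}$, with $0\leq\alpha_l<e_l$ for all $l$, form a basis of $M$. Let $\sigma_i\colon M\to M_i$ be the $k$-linear section that maps each of these monomials to itself, and let $D_i\colon B\to\End_k(M)$ be the corresponding derivation. If $l\neq i$, then $\sigma_i$ commutes with $y_l$, hence $D_i(y_l)=0$. On the other hand, we have
$$D_i(y_i)(y^{\alpha})=\begin{cases} y^{\alpha}/y_i^{e_i-1} & \text{if}\ \alpha_i=e_i-1,\\ 0 & \text{otherwise.}\end{cases}$$

Up to sign, the class $\theta_1\cdots\theta_N$ is represented by the cocycle $(b_1,\ldots,b_N)\mapsto D_1(b_1)\cdots D_N(b_N)$. When we pair it with $h\,dy$, only the identity permutation contributes to (\ref{eq_pairing}), and we get $\tr(hD)$, where $D=D_1(y_1)\cdots D_N(y_N)$. The operator $D$ maps $y_1^{e_1-1}\cdots y_N^{e_N-1}$ to $1$ and all the other monomials in our basis to $0$. Therefore $\tr(hD)$ is the coefficient in the statement.
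\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}]
We may assume that $j<N$. After shrinking $Y$, we may also assume that $E$ is irreducible. Let $R=\cO(H)$ and $A=\cO(E)$. We fix an object $G\in\Dsg(R)$. By Lemma~\ref{lem_ghost}, it is enough to find a nonzero composition of $N-j$ $G$-ghosts.

\medskip

\noindent {\bf Step 1. A family of modules parametrized by $E$}. Let $\frq=(y_1^{e_1},\ldots,y_j^{e_j})\subseteq\cO(Y)$. The algebra $A$ is \'{e}tale over $k[y_{j+1},\ldots,y_N]$ and the surjection $\cO(Y)/\frq\to A$ has nilpotent kernel. This surjection therefore has a section which is a homomorphism of $k[y_{j+1},\ldots,y_N]$-algebras. The section induces a homomorphism
$$A[y_1,\ldots,y_j]/(y_1^{e_1},\ldots,y_j^{e_j})\to\cO(Y)/\frq.$$
This is a homomorphism of \'{e}tale algebras over $k[y_1,\ldots,y_N]/(y_1^{e_1},\ldots,y_j^{e_j})$ that is an isomorphism modulo the nilpotent ideal $(y_1,\ldots,y_j)$, hence it is an isomorphism. By (b), the map $\pi^*$ makes $L:=\cO(Y)/\frq$ an $R$-algebra. We conclude that $L$ is a module over $R\otimes_kA$ which is free of finite rank over $A$.

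\medskip

\noindent {\bf Step 2. The ghosts}. Let $T$ be the complex associated to $G$ in (T1). Then $C=\Hom_R(T,L)$ is a $2$-periodic complex of finitely generated projective $A$-modules. For every finitely generated $A$-module $F$, we have functorial isomorphisms
\begin{equation}\label{eq_Tate}
\Hom_{\Dsg(R)}\big(G,(L\otimes_AF)[i]\big)\simeq H^i(C\otimes_AF).
\end{equation}
Since $A$ is a domain, we can choose a closed point $z\in E$ at which the cokernels of the two differentials of $C$ are free. The localization $C_z$ is then the direct sum of a contractible complex and a complex of free modules with zero differential. It follows that on the category of finitely generated $A$-modules supported at $z$, the functors $F\mapsto H^i(C\otimes_AF)$ are exact.

Suppose that $0\to F'\to F\to F''\to 0$ is an exact sequence of such modules. Since $L$ is flat over $A$, we get an exact triangle
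$$L\otimes_AF'\longrightarrow L\otimes_AF\longrightarrow L\otimes_AF''\overset{\theta}\longrightarrow (L\otimes_AF')[1]$$
in $\Dsg(R)$. By (\ref{eq_Tate}), its second map induces a surjection on $\Hom_{\Dsg(R)}(G,-[i])$ for every $i$. Therefore $\theta$ is a $G$-ghost.

After subtracting constants from $y_{j+1},\ldots,y_N$, we may assume that all the $y_i$ vanish at $z$. We put $e_i=1$ for $i>j$ and use the notation introduced before Lemma~\ref{lem_residue}. We have $B\simeq\cO_{Y,z}/\frn^2\cO_{Y,z}$, hence by (b) the map $\pi^*$ induces a homomorphism
$$\rho\colon R\to B.$$
We denote by $\overline{\theta}_i\in\Ext^1_R(M,M)$ the restriction of $\theta_i$ along $\rho$. For $i>j$, the sequence (\ref{eq_extension}), viewed as a sequence of $R$-modules, is obtained by applying $L\otimes_A-$ to the exact sequence
$$0\longrightarrow k\xrightarrow{\ y_i\ }A_z/\big(y_i^2,\ y_l\ \text{for}\ l>j,\ l\neq i\big)\longrightarrow k\longrightarrow 0.$$
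Consequently, the images of $\overline{\theta}_{j+1},\ldots,\overline{\theta}_N$ in $\Dsg(R)$ are $G$-ghosts.

\medskip

\noindent {\bf Step 3. The product is nonzero}. By (c), the image of $dx$ in $\Omega^N_{B/k}$ is $h\,dy$, where the coefficient of $y_1^{e_1-1}\cdots y_N^{e_N-1}$ in $h$ is $v(z)$. Using (\ref{eq_functorial}) and Lemma~\ref{lem_residue}, we obtain
$$\langle\overline{\theta}_1\cdots\overline{\theta}_N,dx\rangle=\langle\theta_1\cdots\theta_N,h\,dy\rangle=\pm v(z)\neq 0.$$
Hence $\overline{\theta}_1\cdots\overline{\theta}_N$ is nonzero in $\Ext^N_R(M,M)$. By (T2), it remains nonzero in $\Dsg(R)$, and so does its factor $\overline{\theta}_{j+1}\cdots\overline{\theta}_N$. By Step~2, this factor is a composition of $N-j$ $G$-ghosts, as required.
\end{proof}

\begin{eg}
Let $W=x_1^4+ux_2^4$ on $V=\A^3$ and let $\pi\colon\A^3\to V$ be given by $\pi(s,t,u)=(s,st,u)$. The Jacobian of $\pi$ is $s$ and $\pi^*(W)=s^4(1+ut^4)$ lies in $(s^2)^2$. The theorem applies with $j=1$ and $e_1=2$. Together with Lemma~\ref{lem_Orlov}, it shows that the stable category of $k[x_1,x_2]/(x_1^4,x_2^4)$ has dimension at least $2$. One of the two parameters is $u$, which accounts for the lower bound in (\ref{eq_known}). The other one is the slope $t$.
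\end{eg}

\section{Truncated polynomial algebras and group algebras}\label{section_truncated}

For truncated polynomial algebras, we apply the criterion with $\pi$ a monomial map.

\begin{proof}[Proof of Theorem~\ref{thm_blocks}]
Let $V=\A^r\times\A^{r-1}$, with coordinates $x_1,\ldots,x_r,u_2,\ldots,u_r$, and put $u_1=1$. By Lemma~\ref{lem_Orlov}, it is enough to prove the lower bound for the singularity category of the hypersurface defined by
$$W=\sum_{l=1}^bW_l,\quad\text{where}\quad W_l=\sum_{i\in I_l}u_ix_i^{a_i}.$$

Let $m_l$ be the least common multiple of the $a_i$ with $i\in I_l$, and put $w_i=m_l/a_i$ for $i\in I_l$. The vector $(w_i)_{i\in I_l}$ is primitive, hence it is the first column of a square integer matrix of determinant $\pm 1$. This matrix defines a morphism
$$\pi_l\colon Y_l=\A^1\times\G_m^{|I_l|-1}\to\A^{I_l},\quad\text{with}\quad\pi_l^*(x_i)=s_l^{w_i}\mu_i,$$
where $s_l$ is the coordinate on $\A^1$ and the $\mu_i$ are Laurent monomials in the coordinates $t_l$ of the torus. Since the determinant is $\pm 1$, the pull-back of $\bigwedge_{i\in I_l}dx_i/x_i$ is, up to sign, the standard logarithmic volume form in $s_l$ and $t_l$. This holds in every characteristic. We thus have
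\begin{equation}\label{eq_Jacobian}
\pi_l^*\Big(\bigwedge_{i\in I_l}dx_i\Big)=v_l\,s_l^{e_l-1}ds_l\wedge dt_l,\quad\text{where}\quad e_l=\sum_{i\in I_l}w_i=m_l\sigma_l
\end{equation}
and $v_l$ is invertible.

Let $Y=Y_1\times\ldots\times Y_b\times\A^{r-1}$ and let $\pi\colon Y\to V$ be the product of the $\pi_l$ and of the identity of $\A^{r-1}$. We have
$$\pi^*(W_l)=s_l^{m_l}h_l,\quad\text{where}\quad h_l=\sum_{i\in I_l}u_i\mu_i^{a_i}.$$
We now choose the coordinates that define $E$, together with their exponents, treating each $l$ separately.

If $\sigma_l\leq\frac{1}{2}$, then $2e_l\leq m_l$, hence $\pi^*(W_l)\in(s_l^{e_l})^2$. In this case we choose the coordinate $s_l$, with exponent $e_l$.

Suppose that $\frac{1}{2}<\sigma_l\leq 1$. Since all $a_i$ are at least $2$, the set $I_l$ has at least two elements, so it contains some $i\neq 1$. The coefficient of $u_i$ in $h_l$ is invertible, hence we may replace $u_i$ by $h_l$ in our system of coordinates on $Y$. Since $e_l\leq m_l$, we have $\pi^*(W_l)\in(s_l^{e_l},h_l)^2$. In this case we choose the coordinates $s_l$ and $h_l$, with exponents $e_l$ and $1$, respectively.

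The changes of coordinates for different values of $l$ involve disjoint sets of variables, and each is an automorphism of $Y$. We have chosen $j=\sum_l\lceil 2\sigma_l\rceil$ coordinates and their common zero locus is nonempty. Condition (b) in Theorem~\ref{thm_criterion} holds by construction and condition (c) follows from (\ref{eq_Jacobian}). Since $\dim(V)=2r-1$, we obtain the first assertion.

Suppose now that all $a_i$ are equal to $a$ and write $r=ca+r'$, with $0\leq r'<a$. We take $c$ subsets of size $a$ and, if $r'>0$, one subset of size $r'$. Then $j=2c+\lceil 2r'/a\rceil=\lceil 2r/a\rceil$ and we have $2r-1-\lceil 2r/a\rceil=\lfloor 2r(1-\frac{1}{a})\rfloor-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Theorem~\ref{thm_blocks}, applied with $b=1$, gives $\dim\stmod(\Lambda)\geq 2r-2$. By (\ref{eq_Rouquier}) and (\ref{eq_known}), we have
$$2r\leq\dim\stmod(\Lambda)+2\leq\repdim(\Lambda)\leq 2r,$$
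and both assertions follow.

For completeness, we recall the proof of the last inequality. The module $\bigoplus_{m=1}^{a_i}k[x_i]/(x_i^m)$ is the sum of all indecomposable modules over $k[x_i]/(x_i^{a_i})$, hence its endomorphism algebra has global dimension $2$ by \cite{Aus}. The tensor product over $k$ of these $r$ modules is a generator and a cogenerator for $\Lambda$. Its endomorphism algebra is the tensor product of the $r$ endomorphism algebras, and so it has global dimension $2r$.
\end{proof}

It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary~\ref{cor_quantum}]
The algebra $\Lambda_q$ is self-injective and $\repdim(\Lambda_q)\leq 2r$ by \cite{BO}. In view of (\ref{eq_Rouquier}), it is thus enough to show that $\dim\stmod(\Lambda_q)=\dim\stmod(\Lambda)$.

Let $m$ be the order of the subgroup of $k^*$ generated by the $q_{ij}$, so $m$ is invertible in $k$. We grade $\Lambda$ and $\Lambda_q$ by $\Gamma=(\Z/m\Z)^r$, the degree of $x_i$ being the $i$-th standard generator $\epsilon_i$. If $M$ is a $\Gamma$-graded $\Lambda$-module, then the formula
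$$x_i*w=\Big(\prod_{l>i}q_{il}^{\gamma_l}\Big)x_iw\quad\text{for}\quad w\in M_{\gamma}$$
makes $M$ a $\Gamma$-graded $\Lambda_q$-module. This gives an equivalence between the two categories of graded modules, hence between their stable categories. It therefore suffices to show that for $\Lambda_q$, and in particular for $\Lambda$, the graded and the ungraded stable categories have the same dimension.

Let $\Phi$ be the functor that forgets the grading. For an ungraded module $M$, let $\Psi(M)=\bigoplus_{\gamma\in\Gamma}M$, where $x_i$ maps the summand indexed by $\gamma$ to the one indexed by $\gamma+\epsilon_i$ through its action on $M$. If $M$ is graded, then $\Psi\Phi(M)$ is the direct sum of all the degree shifts of $M$, hence it contains $M$ as a direct summand. In particular, both $\Phi$ and $\Psi$ are exact and preserve projective modules, so they induce exact functors between the stable categories. If $M$ is ungraded, then the composition of the diagonal map $M\to\Phi\Psi(M)$ with the sum map $\Phi\Psi(M)\to M$ is multiplication by $m^r$, hence $M$ is a direct summand of $\Phi\Psi(M)$. We conclude by applying Lemma~\ref{lem_dense} to both functors.
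\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_groups}]
We pass to subgroups as in \cite{Rou1} and \cite{Opp1}. By assumption, $G$ has a subgroup $G'\simeq(\Z/p\Z)^r$, and we have $kG'\simeq k[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$. Every $kG'$-module is a direct summand of the restriction of its induced module. Lemma~\ref{lem_dense} and Theorem~\ref{thm_blocks} thus give
$$\dim\stmod(kG)\geq\dim\stmod(kG')\geq\big\lfloor 2r\big(1-\tfrac{1}{p}\big)\big\rfloor-1,$$
and the first assertion follows from (\ref{eq_Rouquier}).

If $p\geq 2r$, then the above lower bound is $2r-2$. Suppose in addition that a Sylow $p$-subgroup $P$ of $G$ is abelian, so that $kP$ is an algebra of the form (\ref{eq_Lambda}) in $r$ variables. Every $kG$-module is a direct summand of a module induced from $P$. Using Lemma~\ref{lem_dense}, (\ref{eq_Rouquier}), and (\ref{eq_known}), we get
$$\dim\stmod(kG)\leq\dim\stmod(kP)\leq 2r-2.\qedhere$$
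\end{proof}

\begin{rmk}
Suppose that ${\rm char}(k)=p$ and $p\leq n<p^2$, and let $w=\lfloor n/p\rfloor$ be the $p$-rank of the symmetric group $S_n$. Bergh and Erdmann \cite{BE} proved that $w+1\leq\repdim(kS_n)\leq 2w$. Corollary~\ref{cor_groups} shows that $\repdim(kS_n)=2w$ whenever $p\geq 2w$.
\end{rmk}

\section{Bounds in terms of the order and of the log canonical threshold}\label{section_lci}

For both results in this section, we may replace $X$ by an open neighborhood of any chosen point, since restriction to an open subset does not increase the dimension of the singularity category. Once the point is chosen, we will thus assume that $X$ is affine, with coordinates $x_1,\ldots,x_n$, and that $Z$ is defined by a regular sequence $f_1,\ldots,f_r$. By Lemma~\ref{lem_Orlov}, it is then enough to prove the bounds for the hypersurface $H$ defined by
$$W=f_1+u_2f_2+\ldots+u_rf_r$$
in $V=X\times\A^{r-1}$, which has dimension $N=n+r-1$.

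\begin{proof}[Proof of Theorem~\ref{thm_order}]
We work in a neighborhood of $P$ in which $x_1,\ldots,x_n$ generate $\frm_P$. Let $e=\min\{n,\lfloor a/2\rfloor\}$, so $e\geq 1$. Consider the morphism
$$\A^n\to\A^n,\quad (s,t_2,\ldots,t_e,x_{e+1},\ldots,x_n)\mapsto(s,st_2,\ldots,st_e,x_{e+1},\ldots,x_n),$$
and let $X'\to X$ be its base change along the \'{e}tale morphism $X\to\A^n$ given by the coordinates. We take $Y=X'\times\A^{r-1}$ and let $\pi\colon Y\to V$ be the induced morphism. Its Jacobian is $s^{e-1}$.

The function $\pi^*(W)$ lies in $(s,x_{e+1},\ldots,x_n)^a$. Since $a\geq 2e$ and $a-1\geq e$, this ideal is contained in $(s^e,x_{e+1},\ldots,x_n)^2$. The common zero locus of $s,x_{e+1},\ldots,x_n$ is the inverse image of $P$, which is nonempty. We can thus apply Theorem~\ref{thm_criterion} to these $j=n-e+1$ coordinates, with exponents $e,1,\ldots,1$. We obtain $\dim\Dsg(H)\geq N-j=r+e-2$.
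\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lct}]
Let $g\colon X'\to X$ be a log resolution of $(X,Z)$. By the definition of the log canonical threshold, there is a prime divisor $D$ on $X'$ such that $\lct(X,Z)=e/m$, where $e-1$ is the coefficient of $D$ in $K_{X'/X}$ and $m$ is the order of vanishing along $D$ of the ideal of $Z$. We choose a general point of $D$ and shrink $X$ around its image, as explained above. We then replace $X'$ by a small affine neighborhood of this point, with coordinates $s,t_2,\ldots,t_n$ such that $D$ is defined by $s$. We may assume that
$$g^*(dx)=v\,s^{e-1}ds\wedge dt\quad\text{and}\quad g^*(f_i)=s^mh_i\quad\text{for}\quad 1\leq i\leq r,$$
where $v$ and at least one of the $h_i$ are invertible. After reordering the $f_i$, we may assume that $h_r$ is invertible.

Let $Y=X'\times\A^{r-1}$ and let $\pi\colon Y\to V$ be the morphism induced by $g$. We have
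$$\pi^*(W)=s^mh,\quad\text{where}\quad h=h_1+u_2h_2+\ldots+u_rh_r.$$
If $\lct(X,Z)\leq\frac{1}{2}$, then $\pi^*(W)\in(s^e)^2$. Theorem~\ref{thm_criterion} applies with $j=1$ and gives $\dim\Dsg(H)\geq n+r-2$.

Suppose now that $\frac{1}{2}<\lct(X,Z)\leq 1$. Since $r\geq 2$ and $h_r$ is invertible, we may replace $u_r$ by $h$ in our system of coordinates on $Y$, and the common zero locus of $s$ and $h$ is nonempty. Since $e\leq m$, we have $\pi^*(W)\in(s^e,h)^2$. Theorem~\ref{thm_criterion} applies with $j=2$ and exponents $e$ and $1$, and gives $\dim\Dsg(H)\geq n+r-3$. In each case, the bound we have obtained is equal to $\lfloor n+r-1-2\lct(X,Z)\rfloor$.
\end{proof}

\end{document}
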